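\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\HH}{\mathcal H}
\newcommand{\GG}{\mathcal G}
\newcommand{\p}{\partial}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\renewcommand{\qedsymbol}{$\blacksquare$}

\begin{document}

\title[A K\"ahler counterexample to Milnor's conjecture]
{A K\"ahler Counterexample to Milnor's Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a torsion-free abelian group of finite positive rank. Then $\Gamma$ is the fundamental group of a complete aspherical K\"ahler manifold with positive Ricci curvature. The case $\Gamma=\Q$ shows that Milnor's finite generation conjecture fails for K\"ahler manifolds.
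\end{abstract}

\maketitle

\section{\bf Introduction}

Let $(M,\omega)$ be a complete K\"ahler manifold, with local potential $f$. Our subject is the inequality
\begin{equation}
\Ric(\omega)=-\sqrt{-1}\,\p\bar\p\log\det(f_{i\bar j})>0
\end{equation}
and the fundamental groups that it allows.

Milnor \cite{Mi} conjectured that a complete Riemannian manifold with $\Ric\ge0$ has finitely generated fundamental group. This holds in dimension three \cite{Liu}, under Euclidean volume growth \cite{An,Li}, and under small linear diameter growth \cite{So}. Wilking \cite{Wi} reduced the conjecture to abelian groups. Bru\`e, Naber and Semola \cite{BNS1,BNS2} disproved it by realizing every subgroup of $\Q/\Z$, in dimension seven and then six.

Their construction is Riemannian, and its groups are torsion groups. In the K\"ahler case, positive bisectional curvature is very restrictive \cite{DPS,OAI}, while Liu and Zhu \cite{LZ} recently found noncompactifiable threefolds with positive Ricci curvature. To our knowledge both parts of the following question have remained open.

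\begin{question}
\begin{enumerate}
\item Does Milnor's conjecture hold for K\"ahler manifolds?
\item Is $\Q$ the fundamental group of some complete Riemannian manifold with $\Ric\ge0$?
\end{enumerate}
\end{question}

One construction answers both.

\begin{theorem}\label{main}
For every $m\ge1$ there is an integer $n_0(m)$ with the following property. Let $\Gamma$ be a torsion-free abelian group of rank $m$, and let $n\ge n_0(m)$. Then there is a complete K\"ahler manifold $(M,\omega)$ of complex dimension $n$ such that
\begin{enumerate}
\item $\Ric(\omega)>0$;
\item $\pi_1(M)\cong\Gamma$, and the universal cover of $M$ is contractible.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
A torsion-free abelian group is the fundamental group of a complete K\"ahler manifold with positive Ricci curvature if and only if it has finite rank. In particular $\Q$ occurs, and Milnor's conjecture fails for K\"ahler manifolds.
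\end{corollary}

We do not compute $n_0(m)$, and we make no claim about low dimensions or about Ricci-flat metrics.

Theorem \ref{main} follows from an extension theorem, which needs some notation. Fix a small $\eps>0$. For a function $\phi\ge0$ on a complex manifold $X$, and for $\zeta\in\C^k$, put
\begin{equation}\label{model}
\Phi[\phi]=\tfrac23t^{3/2}+\eps^{-1}t^{-\eps}\phi,\qquad
\omega[\phi]=\sqrt{-1}\,\p\bar\p\min_{t>0}\big(\Phi[\phi]+|\zeta|^2e^{-t}\big).
\end{equation}
A K\"ahler metric on $X\times\C^k$ \emph{has end $\phi$} if it is a constant multiple of $\omega[\phi]$ outside a compact set. Let $(z,w,\zeta)$ be the coordinates on
$$Y=(\C^*)^m\times\C\times\C^k,$$
and let $\rho=(\log|z_1|^2,\dots,\log|z_m|^2)$. A K\"ahler metric on $Y$ is \emph{standard} if it has positive Ricci curvature and end $q(\rho)+c|w|^2$, where $q$ is a positive definite quadratic form and $c>0$.

\begin{theorem}\label{ext}
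There are $\eps>0$ and $k_0=k_0(m)$ such that the following hold for $k\ge k_0$.
\begin{enumerate}
\item Standard metrics on $Y$ exist, and they are complete.
\item Let $\omega$ be standard, let $U\Subset Y$ be open, and let $d\ge1$ be an integer. Then there are a standard metric $\omega'$ and a holomorphic embedding $\iota:U\to Y$ with $\iota^*\omega'=\omega$. The first $m$ components of $\iota$ are $(z_1,\dots,z_{m-1},z_m^de^{w/R})$ for some $R>0$.
\end{enumerate}
\end{theorem}

To prove (2) we roll the $w$-plane into a cylinder, change the basis of the resulting torus, cap off one circle, and open the cap into a plane again. The difficulty is that one $k$ must work for all $\omega$, $U$ and $d$. Here one blows down the potential, so that every estimate is made at unit size with constants that do not see the scale, and one obtains completeness from a gradient bound for a proper function. Li and Sheng \cite{LS} use a similar rescaling to prove rigidity. We use ours to make infinitely many modifications with uniform constants.

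Several ingredients have earlier sources. The potential in \eqref{model} is a form of Calabi's ansatz \cite{Ca}, written by means of Kiselman's minimum principle \cite{Ki}. A high-dimensional auxiliary factor supplies positive Ricci curvature in the examples of Wei \cite{We}, which extend those of Nabonnand \cite{Na}. Slow changes of the geometry at infinity are used in \cite{CN,BNS1}, and for K\"ahler metrics in \cite{Ka,DZ}. Our embeddings are modelled on the dyadic solenoid, which is discussed in connection with Milnor's conjecture in \cite{SS} and occurs for H\'enon maps in \cite{HO}.

Throughout, $\theta=\frac34+\frac\eps2$ and $D=t\p_t$. We fix a smooth function $0\le\chi\le1$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$.

\section{\bf Proof of Theorem \ref{ext}}

\subsection{\bf Estimate of the Ricci curvature}\label{s:ric}
Let $\dim X=m+1$. We regard a function $F(x,t)$ as a function on $X\times\C$ by writing $t=\tau+\bar\tau$. Its Levi form on a vector $V=(v,\sigma)$ is denoted by $\HH F(V)$. For a smooth function $\Phi$ on an open subset of $X\times\R$, set
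$$\nu=\Phi_t,\qquad Z=\{\nu\ge0\},\qquad \Phi^T(x,t)=T^{-3/2}\Phi(x,Tt).$$

We say that $\Phi$ is \emph{$A$-regular} at a point if there are $T\ge1$, $\lambda\in(0,A]$, local holomorphic coordinates $(x',x'')\in\C^m\times\C$ on $X$, and a decomposition
$$\Phi^T=F(x',t)+\lambda^2G(x',x'',t)$$
with the following properties at the corresponding point. Here
$$\|V\|^2=|v'|^2+\lambda^2|v''|^2+|\sigma|^2 .$$
\begin{enumerate}
\item[(R1)] The derivatives of $F$ and $G$ of orders $1,\dots,4$ are bounded by $A$.
\item[(R2)] $\HH\Phi^T(V)\ge A^{-1}\|V\|^2$ and $-\HH(\p_t\Phi^T)(V)\ge A^{-1}\|V\|^2$.
\item[(R3)] $\HH\log G_{x''\bar x''}(V)\le A\|V\|^2$.
\end{enumerate}
Up to increasing $A$, conditions (R1) and (R2) survive changes of $F$ and $G$ with small $4$-jets. When $\lambda=1$ they imply (R3) with a larger $A$.

Where $\nu\ge0$ and $\nu_t>0$, the equation
\begin{equation}\label{crit}
|\zeta|^2e^{-t}=\nu(x,t)
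\end{equation}
determines $t$ locally as a smooth function of $(x,\zeta)\in X\times\C^k$. We put
$$\varphi=\Phi(x,t)+|\zeta|^2e^{-t},\qquad \omega_\Phi=\sqrt{-1}\,\p\bar\p\varphi .$$
For $\Phi=\Phi[\phi]$ with $\phi$ independent of $t$, this is $\omega[\phi]$.

Suppose that $\Phi$ is regular on $Z$, that $Z$ is closed, and that for each $x$ the function $\Phi$ has the form \eqref{model}, up to a constant factor, for all large $t$. Since $\nu_t>0$ on $Z$, each fibre of $Z\to X$ is a half-line on which $e^t\nu$ increases to infinity. So \eqref{crit} has at most one solution $t$ for each $(x,\zeta)$. If $t$ is bounded below on $Z$, then $\omega_\Phi$ is defined on all of $X\times\C^k$. If instead $\Phi$ is given for $t\ge T_0$ and agrees with $\Phi[\phi]$ near $t=T_0$, then $\omega_\Phi$ is defined outside the set $\{|\zeta|^2<e^{T_0}\nu(x,T_0)\}$. It agrees with $\omega[\phi]$ near the boundary of that set. This is how we shall modify ends.

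\begin{lemma}\label{ric}
Let $\Phi$ be $A$-regular at $(x,t)$, and let $k\ge k_0(m,A)$. Then $\omega_\Phi>0$ and $\Ric(\omega_\Phi)>0$ at every point $(x,\zeta)$ satisfying \eqref{crit}.
\end{lemma}

\begin{proof}
In this proof $C$ depends only on $m$ and $A$. For a $(1,0)$-vector $u=(v,v_\zeta)$ put
$$\sigma=\p t(u),\quad V=(v,\sigma),\quad S=t_{u\bar u},\quad W=e^{-t}|v_\zeta-\sigma\zeta|^2 .$$
The chain rule gives $f_{u\bar u}=\HH f(V)+f_tS$ for any $f(x,t)$. Hence, by \eqref{crit},
\begin{equation}\label{metric}
\varphi_{u\bar u}=\HH\Phi(V)+W,\qquad (\nu+\nu_t)S=W-\HH\nu(V).
\end{equation}
In particular $\omega_\Phi>0$.

The Levi form of $\Phi+|\zeta|^2e^{-t}$ in the variables $(x,\zeta,\tau)$ has determinant $e^{-kt}\det\HH\Phi$, and its $\tau\bar\tau$ entry is $\nu+\nu_t$. Since \eqref{crit} is the critical point equation in $t$, the Levi form of $\varphi$ is the Schur complement of this entry. Thus
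\begin{equation}\label{det}
-\log\det(\varphi_{i\bar j})=kt+\log\big(|\zeta|^2e^{-t}+\nu_t\big)-\log\det\HH\Phi .
\end{equation}

Call a function \emph{tame} if it has the form $E_0(x',t)+\lambda^2E_1(x',x'',t)$, where the $2$-jets of $E_0$ and $E_1$ at the point are bounded by $C$. Products of tame functions are tame. If $E$ is tame and $E\ge1/C$, then
\begin{equation}\label{tame}
|\HH\log E(V)|\le C\|V\|^2 .
\end{equation}
The function $\p_t^2\Phi^T$ is tame and at least $1/A$. Moreover $G_{x''\bar x''}\ge1/A$ and $\det\HH\Phi^T=\lambda^2G_{x''\bar x''}E$, where
$$E=\det\Big(F_{a\bar b}+\lambda^2\big(G_{a\bar b}-G_{a\bar x''}G_{x''\bar b}/G_{x''\bar x''}\big)\Big)$$
and $a,b$ run over $x'$ and $\tau$. This $E$ is tame, and $E\ge A^{-m-1}$ by (R2).

Now undo the blow-down, still measuring $\|V\|$ in the blown-down variables. By \eqref{tame} and (R3), both $f_1=\log\nu_t$ and $f_2=-\log\det\HH\Phi$ satisfy
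$$\HH f_i(V)\ge-C\|V\|^2,\qquad |\p_tf_i|\le C/T\le C .$$
We also have $\nu+\nu_t\le CT^{1/2}$ and $-\HH\nu(V)\ge A^{-1}T^{1/2}\|V\|^2$. So \eqref{metric} gives $\|V\|^2\le CS$, and $S>0$ for $u\ne0$. It follows that $(f_i)_{u\bar u}\ge-CS$.

Finally, for holomorphic $h_i$ and real $g_i$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{logsum}
\Big(\log\sum_i|h_i|^2e^{g_i}\Big)_{u\bar u}\ge\sum_ip_i\,(g_i)_{u\bar u},\qquad
p_i=\frac{|h_i|^2e^{g_i}}{\sum_j|h_j|^2e^{g_j}} .
\end{equation}
Applying this to the middle term of \eqref{det}, we get $\Ric(u,\bar u)\ge(k-C)S$.
\end{proof}

From now on $C$, $c$ and $A$ denote positive constants depending only on $m$, except that $c$ in an end $q(\rho)+c|w|^2$ is arbitrary. The constant $A$ is increased finitely many times, and $k_0$ is chosen last. The large parameters $T$ and $L$ may depend on everything.

\subsection{\bf Estimate of the model potentials}
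Let $K\ge4$ be the absolute constant of Lemma \ref{K} below, and fix $\eps=1/(64K)$. We allow $\phi$ to depend on $t$ in the formula for $\Phi[\phi]$. Then
$$\Phi[\phi]^T=\Phi[\phi^T],\qquad\text{where }\ \phi^T(x,t)=T^{-2\theta}\phi(x,Tt),$$
and $\nu=t^{1/2}-t^{-1-\eps}(\phi-\eps^{-1}D\phi)$. In particular,
\begin{equation}\label{dom}
|D\phi|\le\tfrac\eps2\phi\ \text{ and }\ \nu\ge0\quad\Longrightarrow\quad\phi\le2t^{2\theta}.
\end{equation}

\begin{lemma}\label{mod}
Let $\phi$ be independent of $t$, and write $g=\phi_{v\bar v}\ge0$. Suppose that at some point $0\le\phi\le2K$ and
\begin{equation}\label{grad}
|\p\phi(v)|^2\le2\phi\,g\quad\text{for all }v.
\end{equation}
Then at $t=1$ both $\HH\Phi[\phi](V)$ and $-\HH\nu(V)$ are at least $\eps(g+|\sigma|^2)$.
\end{lemma}

\begin{proof}
For $b>0$ and $0<\kappa<1$ we have, at $t=1$,
\begin{align*}
\HH(t^{-b}\phi)(V)&=g-2b\re\big(\p\phi(v)\bar\sigma\big)+b(b+1)\phi|\sigma|^2\\
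&\ge\kappa g+b\Big(b+1-\frac{2b}{1-\kappa}\Big)\phi|\sigma|^2 .
\end{align*}
For $(b,\kappa)=(\eps,\frac12)$ the last coefficient is positive. For $(b,\kappa)=(1+\eps,\eps)$ it is at least $-4\eps$. Since $\HH(\frac23t^{3/2})=\frac12|\sigma|^2$, $-\HH t^{1/2}=\frac14|\sigma|^2$ and $4\eps\phi\le\frac18$, the lemma follows.
\end{proof}

Inequality \eqref{grad} holds for the square of a pluriharmonic function, and it is preserved under sums. We now fix $\delta=\delta(m)>0$ small enough for the next two lemmas.

\begin{lemma}\label{flat}
\begin{enumerate}
\item Suppose that in some local coordinates $\phi^T=\phi^\circ+e$. Assume that $\phi^\circ$ is a sum of squares of real affine functions of $x$, and that the eigenvalues of its Levi form lie in $[\frac12,2]$. If $\phi^\circ\le3$ at $x$, and the $4$-jet of $e$ at $(x,1)$ is at most $\delta$, then $\Phi[\phi]$ is $A$-regular at $(x,T)$.
\item Let $X=(\C^*)^m\times\C$ and $\xi=(\rho,\re w,\im w)$, or let $X=(\C^*)^{m+1}$ and $\xi=(\log|z_i|^2)_{i\le m+1}$. Let $q_0,q_1$ be positive definite forms. A metric with $\Ric>0$ and end $q_0(\xi)$ can be changed, outside any given compact set, into one with $\Ric>0$ and end $q_1(\xi)$.
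\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take $\lambda=1$. The real Hessian of $\phi^\circ$ is bounded by its Levi form, and its gradient is bounded by \eqref{grad}. So $\Phi[\phi^\circ]$ satisfies (R1), and it satisfies (R2) by Lemma \ref{mod}. Both conditions survive the perturbation $e$.

(2) Join $q_0$ to $q_1$ by positive definite forms $q(t)$, constant for $t\le T_0$ and for large $t$. Traverse the path so slowly in $\log t$ that $|D^jq|\le\delta'q$ for $1\le j\le4$, with $\delta'\ll\delta$. Put $\phi=q(t)(\xi)$. By \eqref{dom}, $\phi\le2t^{2\theta}$ on $Z$. At $(x,T)\in Z$ choose coordinates, linear in the variables $\log z_i$ and $w$, in which $\phi^\circ=\phi^T(\cdot,1)$ has the identity as its Levi form. Then $\phi^T-\phi^\circ$ has $4$-jet at most $C\delta'$. Apply (1) and Lemma \ref{ric}.
\end{proof}

Next we treat cigars and cones in the $w$-plane. Put $\ell=\log(1+|w|^2)$ and $\varrho=\log|w|^2$. For $0\le\beta_0\le\beta_1\le1$ consider a positive function
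$$H(\ell,t)=c_0(t)^2e^{-\beta_0\ell}+c_1(t)^2e^{-\beta_1\ell}.$$
Let $\Theta=\Theta_H(w,t)$ be the smooth radial function with $\Theta(0,t)=0$ and $\Theta_{w\bar w}=e^{-\ell}/H$. As $\varrho(\ell)=\ell+\log(1-e^{-\ell})$, we have
\begin{equation}\label{Theta}
\Theta_{\varrho\varrho}=\frac{1-e^{-\ell}}{H},\qquad
\Theta_\varrho=\int_0^\ell\frac{d\ell'}{H(\ell')},\qquad
\Theta=\int_0^\ell\frac{\varrho(\ell)-\varrho(\ell')}{H(\ell')}\,d\ell' .
\end{equation}
The function $\Theta_{\varrho\varrho}$ increases with $\varrho$, so $\Theta_\varrho^2\le2\Theta\,\Theta_{\varrho\varrho}$. Thus $\Theta$ satisfies \eqref{grad}, and $\sqrt\Theta$ is subharmonic. Since $H$ is nonincreasing in $\ell$,
\begin{equation}\label{low}
\Theta\ge\frac{y^2}{2H(\ell-y)}\qquad(0\le y\le\ell).
\end{equation}

\begin{lemma}\label{cigar}
Fix $(w_0,T)$ with $T\ge1$, and put $\ell_0=\ell(w_0)$. Suppose that at $t=T$
\begin{equation}\label{slow}
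\sum_{i=0,1}|D^jc_i|^2e^{-\beta_i\ell}\le\delta^2H\qquad(1\le j\le4,\ \ 0\le\ell\le\ell_0).
\end{equation}
Then the following hold at $(w_0,T)$.
\begin{enumerate}
\item $|D\Theta|\le C\delta\,\Theta$.
\item There are a coordinate $x''$ near $w_0$ and a number $\mu>0$, with $\mu^2\le C(\Theta+H(0,T)^{-1})$, such that $\hat\Theta=\Theta/\mu^2$ has $\hat\Theta_{x''\bar x''}\ge c$. The $4$-jet of $\hat\Theta$ in $(x'',t/T)$ is bounded by $C$, and the derivatives involving $t$ are bounded by $C\delta$.
\item If also $H(0,T)\ge T^{-2\theta}$, then $\Phi[|\rho|^2+\Theta]$ is $A$-regular at each point $(z,w_0,T)$ where $|\rho|^2+\Theta\le2T^{2\theta}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{slow}, $|D^j(1/H)|\le C\delta/H$ for $\ell\le\ell_0$. So \eqref{Theta} gives $|D^j\Theta|\le C\delta\Theta$ and $|D^j\Theta_\varrho|\le C\delta\Theta_\varrho$. This proves (1).

If $|w_0|\le3$, take $x''=w$ and $\mu^2=1/H(0,T)$. Then (2) follows from $\beta_i\le1$ and \eqref{slow}.

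If $|w_0|>3$, let $y$ be the largest number in $[1,\ell_0/2]$ with $H(\ell_0-y)\le eH(\ell_0)$. It exists because $\beta_i\le1$. Take
$$x''=y^{-1}\log w,\qquad \mu^2=y^2/H(\ell_0).$$
By \eqref{low}, $\mu^2\le2e\,\Theta$. The function $H$ is nonincreasing and log-convex in $\ell$. Whether or not $y=\ell_0/2$, this gives
$$H(\ell_0-b)\ge e^{b/y-2}H(\ell_0)\qquad(0\le b\le\ell_0).$$
Inserting this in \eqref{Theta}, we obtain $\Theta\le C\mu^2$ and $y\Theta_\varrho\le C\mu^2$. Next, $(\beta_iy)^a\le a!\,e^{\beta_iy}$ gives
$$y^a|\p_\ell^aH(\ell_0)|\le CH(\ell_0-y)\le CH(\ell_0)\qquad(a\le4).$$
By \eqref{slow} at $\ell_0-y$, the same bound holds for $D^jH$ with $C\delta$ in place of $C$. Finally $y^ae^{-\ell_0}\le C$. With the formula for $\Theta_{\varrho\varrho}$, these bounds prove (2).

For (3), take $x'=T^{-\theta}\log z$ and $\lambda=T^{-\theta}\mu\le C$. Then (2) gives (R1). Lemma \ref{mod} gives (R2) for the function frozen at $t=T$, and the $t$-derivatives of $\hat\Theta$ cause errors of at most $C\delta\|V\|^2$. For (R3), observe that
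$$1/\Theta_{w\bar w}=\sum_ic_i(t)^2(1+|w|^2)^{1-\beta_i},$$
and that $\log(1+|w|^2)$ is subharmonic. By \eqref{logsum} and \eqref{slow}, in the blown-down variables,
$$\HH\log\Theta_{w\bar w}(V)\le\frac CH\sum_i\big(|c_ic_i''|+|c_i'|^2\big)e^{-\beta_i\ell}\,|\sigma|^2\le C|\sigma|^2 .$$
A term with $c_i(T)=0$ has vanishing gradient and nonnegative Levi form, so it may be omitted. This proves (R3).
\end{proof}

\subsection{\bf A potential with two centers}
To cap off a cylinder we need a potential that is even about the position of the cap. For $(a,r,s)\in\R^m\times\R\times\R$ put
$$\Phi_0(a,r,s)=\tfrac23s^{3/2}+\eps^{-1}s^{-\eps}(|a|^2+r^2),$$
$$t_\pm=s\pm2r,\qquad q_\pm=|a|^2+(r\pm1)^2 .$$
On $\{t_\pm>0\}$ define
$$P=\Phi_0(a,r-1,t_-)+\Phi_0(a,r+1,t_+)-(2-4^{-\eps})\,s .$$
This function is even in $r$. Writing $\nu_\pm=t_\pm^{1/2}-q_\pm t_\pm^{-1-\eps}$, we have
$$P_s=\nu_-+\nu_+-\nu_+(o),$$
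where $o=(0,1,2)$ is the point at which $q_-=t_-=0$.

\begin{lemma}\label{K}
There is an absolute constant $K\ge4$ such that, for every $0<\eps\le\frac14$, the inequality $P_s\ge0$ implies $q_\pm\le\frac K2t_\pm^{2\theta}$.
\end{lemma}

\begin{proof}
The constants in this proof are absolute. By symmetry assume $r\ge0$, so that $t_-\le t_+$ and $q_+\ge1$. Since $\nu_+(o)>0$, the hypothesis gives
\begin{equation}\label{qq}
q_\pm t_\pm^{-1-\eps}\le2t_+^{1/2}.
\end{equation}
Hence $q_+\le2t_+^{2\theta}$ and $t_+\ge\frac12$. Also $t_+=t_-+4r\le t_-+6t_+^\theta$ with $\theta\le\frac78$, so $t_+\le2t_-+C$. If $t_-\ge1$, the bound for $q_-$ now follows from \eqref{qq}.

If $t_-\le1$, then $\frac12\le t_+\le C$ and $q_+\le C$. On this set $\nu_+$ is Lipschitz, so $\nu_+-\nu_+(o)\le C(t_-+\sqrt{q_-})$. Therefore
$$q_-t_-^{-1-\eps}\le t_-^{1/2}+Ct_-+C\sqrt{q_-}\le Ct_-^{1/2}+\tfrac12q_-t_-^{-1-\eps},$$
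which is the required bound.
\end{proof}

Let $\GG=\{t_\pm>0,\ q_\pm\le Kt_\pm^{2\theta}\}$. This set is symmetric in $r$, and it is convex because $\theta<1$.

\begin{lemma}\label{two}
There are $0<s_0<s_1$, an affine function $l(r)$, and a smooth function $\tilde P$ on $\GG$, even in $r$, such that
\begin{enumerate}
\item $\tilde P$ and $-\tilde P_s$ have positive definite real Hessians;
\item $\tilde P_s<0$ on $\GG\cap\p\GG$;
\item $\tilde P=\Phi_0(a,r-1,t_-)+l(r)$ for $t_-\le s_0$, and $\tilde P=2\Phi_0(a,r,s)$ for $s\ge2s_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{mod} and scaling, $\Phi_0$ and $-\p_s\Phi_0$ have positive definite Hessians where $|a|^2+r^2\le2Ks^{2\theta}$. So $P$ satisfies (1), and it satisfies (2) by Lemma \ref{K}.

The function $P-\Phi_0(a,r-1,t_-)$ is smooth near $o$, and its derivatives in $a$ and $s$ vanish at $o$. Write it as $l(r)+\mathcal R$, where $\mathcal R$ vanishes to second order at $o$. Divide $t_-$ by $s_0$, divide $a$ and $r-1$ by $s_0^\theta$, and divide the potential by $s_0^{3/2}$. This blow-up preserves $\Phi_0(a,r-1,t_-)$. It makes $\mathcal R$ of size $O(s_0^{2\theta-3/2})=O(s_0^\eps)$ in $C^4$ on compact sets. Hence for small $s_0$ we may subtract $\chi(t_-/s_0)\mathcal R$, and its mirror image, without losing (1) or (2).

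At infinity, since $\theta<1$,
$$s_1^{-3/2}P(s_1^\theta a,s_1^\theta r,s_1s)\longrightarrow2\Phi_0(a,r,s)\qquad(s_1\to\infty)$$
smoothly on compact subsets of $\{s>0\}$. The rescaled sets $\GG$ converge to $\{|a|^2+r^2\le Ks^{2\theta}\}$. So for large $s_1$ we may add $(1-\chi(s/s_1))(2\Phi_0-P)$, again keeping (1) and (2).
\end{proof}

The function $\tilde P$ is fixed once and for all.

\subsection{\bf Proof of Theorem \ref{ext}}
\emph{Part (1).} Let $\phi=|\rho|^2+|w|^2$ and $\Phi=\Phi[\phi]-\chi(t/L)\,t$, with $L$ large. Then $t\ge1$ and $\phi\le2t^{2\theta}$ on $Z$. For $t\le L$ the extra term is linear in $t$. For $t\ge L$ its blow-down has $4$-jet $O(L^{-1/2})$. So Lemma \ref{flat}(1) shows that $\Phi$ is $A$-regular on $Z$, and $\omega_\Phi$ is a standard metric.

For any standard end, \eqref{metric} and Lemma \ref{mod} give
$$\omega[\phi](u,\bar u)\ge\eps\,t^{-1/2}|\p t(u)|^2 .$$
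Thus the proper function $t^{3/4}$ has bounded gradient at infinity, and the metric is complete.

\medskip
\emph{Part (2).} We make four modifications. Each one leaves the metric unchanged on a prescribed compact set, which we take to contain the image of $U$. Each new potential is $A$-regular on $Z$, so Lemma \ref{ric} keeps the Ricci curvature positive. A constant factor in front of an end plays no role, and we suppress it.

\medskip
\noindent\emph{Step 1. From a plane to a cylinder.}
Let $B=B(m)>0$ be small. By Lemma \ref{flat}(2) we may assume that the end is
$$|\rho|^2+(\re w)^2+B(\im w)^2 .$$
Fix a smooth $2\pi$-periodic function $h$ with $h(y)=y^2$ on $[-1,1]$ and $h\ge1$ on the rest of $[-\pi,\pi]$. Then $|h'|^2\le Ch$. For large $L$ put $R=L^\theta$, and on $(\C^*)^m\times(\C/2\pi\sqrt{-1}R\Z)$ set
$$\phi=|\rho|^2+(\re w)^2+\chi(t/L)\,BR^2\,h(\im w/R).$$
While $t^{2\theta}<BR^2$, the set $Z$ and the potential near it are the old ones. So any given compact set embeds isometrically when $L$ is large.

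If $B$ is small, then $\phi\le2t^{2\theta}$ on $Z$. Blow down at $(x,T)\in Z$, using the coordinates $T^{-\theta}(\log z,w)$, and let $e$ be the last term of $\phi^T$.
\begin{itemize}
\item If $T<L$, then $e\le1$ and $|de|\le C\sqrt{Be}$. The derivatives of $e$ of orders $2,3,4$ are at most $CB$, because $T^\theta\le R$.
\item If $L\le T\le2L$, the whole $4$-jet of $e$ is at most $CB$.
\item If $T>2L$, then $e=0$.
\end{itemize}
Absorbing the value of $e$ at the point into $\phi^\circ$, we may apply Lemma \ref{flat}(1). With $z_{m+1}=e^{w/R}$, we obtain a metric on $(\C^*)^{m+1}\times\C^k$ whose end is a positive definite form in the $\log|z_i|^2$.

\medskip
\noindent\emph{Step 2. Change of basis.}
The map $(z_m,z_{m+1})\mapsto(z_m^dz_{m+1},z_m)$ is an automorphism of $(\C^*)^2$. Call the new coordinates $(z_m,w)$, so that now $w\in\C^*$. By Lemma \ref{flat}(2) we may change the end to $|\rho|^2+(\log|w|^2)^2$.

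\medskip
\noindent\emph{Step 3. From a cylinder to a cigar.}
Choose $L$ large so that $N=2L^{1-\theta}$ is an integer, and put $\eta=L^{-\theta}$. Define
$$w'=e^{1/(2\eta)}w,\qquad \zeta'=(w')^N\zeta,\qquad t'=t+N\log|w'|^2 .$$
The map $(z,w,\zeta)\mapsto(z,w',\zeta')$ embeds $(\C^*)^{m+1}\times\C^k$ in $Y$, and $|\zeta'|^2e^{-t'}=|\zeta|^2e^{-t}$. So the old end is also described by the construction of \S\ref{s:ric} in the variables $(z,w',\zeta',t')$.

Put $s=t'/L$ and $r_0=\eta\log|w'|^2$. Then $t/L=s-2r_0$, and the blow-down of the old potential at scale $L$ is $\Phi_0(\eta\rho,r_0-1,s-2r_0)$. Adding the pluriharmonic function $l(r_0)$ changes neither $\nu$ nor the metric. Thus for $t\le s_0L$ the old end is given by $\tilde P(\eta\rho,r_0,s)$.

Let $\Theta=\Theta_H(w')$ with $H\equiv\frac12$, and set
$$r=\eta\sqrt\Theta,\qquad \Psi=\tilde P(\eta\rho,r,s).$$
Since $\tilde P$ is even in $r$, we can write $\tilde P=f(a,r^2,s)$ with $f$ smooth \cite{Wh}. So $\Psi$ is smooth across $w'=0$. We claim that $\Psi$ satisfies (R1)--(R3), uniformly in $\eta\le1$, over the compact set
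$$\GG'=\GG\cap\{t_\pm\ge s_0/8,\ s\le2s_1\}.$$

Take $x'=\eta\log z$. Take $x''$, $\mu$ and $\hat\Theta$ from Lemma \ref{cigar}(2), and put $\lambda=\eta\mu$. Then $r^2=\lambda^2\hat\Theta$ and $\lambda^2\le C(r^2+\eta^2)\le C$. Write $f(a,b,s)=f(a,0,s)+bf_1(a,b,s)$. This gives the required decomposition, with
$$G=\hat\Theta\,f_1(\eta\rho,\lambda^2\hat\Theta,s),$$
and (R1) follows.

Let $Q$ be either $\tilde P$ or $-\tilde P_s$. Its real Hessian is at least $c$ on $\GG'$. Since $\GG'$ is convex and symmetric and $Q$ is even in $r$, we have $Q_r\ge cr$ for $r\ge0$. As $r$ is subharmonic, for $w'\ne0$ we get
\begin{align*}
\HH\big(Q(\eta\rho,r,s)\big)(V)&\ge c\big(|v'|^2+|\sigma|^2+|\p r(v)|^2+r\,r_{v\bar v}\big)\\
&=c\big(|v'|^2+|\sigma|^2+\tfrac12(r^2)_{v\bar v}\big)\ge c\|V\|^2 .
\end{align*}
By continuity this holds at $w'=0$ too, which proves (R2). Finally,
$$G_{x''\bar x''}=\hat\Theta_{x''\bar x''}\,E,\qquad
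E=f_b+\lambda^2f_{bb}\,|\hat\Theta_{x''}|^2/\hat\Theta_{x''\bar x''} .$$
The function $E$ is tame, and $E\ge c$ by (R2). Also $-\log\hat\Theta_{x''\bar x''}$ is subharmonic, since $\Theta_{w'\bar w'}=2/(1+|w'|^2)$. Now \eqref{tame} gives (R3), and the claim is proved.

By \eqref{Theta}, $\Theta=\varrho^2+\text{const}+O(e^{-\varrho})$ with all derivatives, where $\varrho=\log|w'|^2$. Hence, as $\eta\to0$, the difference $r-r_0$ tends to $0$ in $C^4$ as a function of $r_0\in[\frac12,2]$. For large $L$ we can therefore pass from $\tilde P(\eta\rho,r_0,s)$ to $\Psi$ with the cut-off $\chi(4t/(s_0L))$. In the transition region (R1) and (R2) hold with $\lambda=1$.

Keep the old metric on the compact set $\{t\le s_0L/4\}$, and use the resulting potential, scaled back by $L$, outside it. By Lemma \ref{two}(2), the remaining part of $Z$ is closed and stays away from the boundary of the domain of the potential. Over each point $(z,w')$ it is a half-line, which begins either at $\nu=0$ or on the boundary of the old piece. As in \S\ref{s:ric}, we obtain a K\"ahler metric on all of $Y$.

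For $t'\ge2s_1L$ the potential is $2\Phi[|\rho|^2+\Theta]$, which is $A$-regular by Lemma \ref{cigar}(3). After dividing $\zeta'$ by $\sqrt2$, the new metric has end $|\rho|^2+\Theta_H$ with $H\equiv\frac12$. We drop the primes.

\medskip
\noindent\emph{Step 4. From a cigar to a plane.}
Let $\delta_1=\delta_1(m)>0$ be much smaller than $\delta$. Suppose that the end is $|\rho|^2+\Theta_H$ with $H=\gamma^2e^{-\beta_0\ell}$, where $\gamma>0$ and $\beta_0<1$. We shall replace $H$ by a constant multiple of $e^{-\beta_1\ell}$. If $\beta_0>0$ we take
$$\beta_1=\min\{1,\ \beta_0/(1-\delta_1/2)\}.$$
If $\beta_0=0$ we choose $\beta_1>0$ below.

Take $T$ large with $\gamma^2\ge T^{-2\theta}$, and then $L\gg T$. Put $c_0=\gamma\chi(t/L)$. For $t\le2T$ put $c_1=\delta_1\gamma(1-\chi(t/T))$. Continue $c_1$ as a nondecreasing function which is a multiple of $t^{\delta_1}$ on $[4T,L]$ and is constant for $t\ge2L$, with $|D^jc_1|\le C\delta_1c_1$ for $t\ge2T$ and $1\le j\le4$. For large $L$ we have $H(0,t)\ge\gamma^2$ throughout. For $t\le L$ and for $t\ge2L$, condition \eqref{slow} holds for all $\ell$.

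For $L\le t\le2L$ we use the potential only on $\{\ell<\ell_*\}$, where $\ell_*$ is chosen so that
\begin{equation}\label{star}
\Theta>2t^{2\theta}\ \text{ at }\ell=\ell_*,\qquad
\gamma^2e^{-\beta_0\ell}\le\delta_1^2c_1^2e^{-\beta_1\ell}\ \text{ for }\ell\le\ell_* .
\end{equation}
The second inequality gives \eqref{slow} for $\ell\le\ell_*$. By Lemma \ref{cigar}(1) and \eqref{dom}, the first then shows that $Z$ does not reach $\{\ell=\ell_*\}$. So Lemma \ref{cigar}(3) applies on all of $Z$. It remains to arrange \eqref{star}. On $[L,2L]$ the function $c_1$ is comparable to $L^{\delta_1}$, with constants independent of $L$ and $\beta_1$.

If $\beta_0=0$, first take $L$ so large that $e\gamma^2\le\delta_1^2c_1(L)^2$. By \eqref{low}, $\Theta\ge\ell^2/(2H(0,t))$, and $H(0,t)$ does not depend on $\beta_1$. So we can choose $\ell_*\ge1$ satisfying the first inequality. Then $\beta_1=1/\ell_*$ gives the second.

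If $\beta_0>0$, take $\ell_*=3\beta_1^{-1}\log L$. For $\ell\le\ell_*$,
$$\frac{\gamma^2e^{-\beta_0\ell}}{c_1^2e^{-\beta_1\ell}}=O\big(L^{3(1-\beta_0/\beta_1)-2\delta_1}\big)=O\big(L^{-\delta_1/2}\big).$$
Thus $H(\ell_*,t)=O(L^{2\delta_1-3})$. By \eqref{low} with $y=1$, the value of $\Theta$ at $\ell_*$ is at least a constant times $L^{3-2\delta_1}$. So \eqref{star} holds for large $L$.

Starting from $\beta_0=0$, finitely many repetitions bring us to $\beta_1=1$. The constant $A$ is the same in each repetition. When $H$ is a multiple of $e^{-\ell}$, the function $\Theta_H$ is a multiple of $|w|^2$. So the final metric $\omega'$ is standard.

Let $\iota$ be the composition of the embeddings in Steps 1--3. Steps 3 and 4 do not change $z$, so $\iota$ has the stated form. \hfill$\blacksquare$

\section{\bf Proof of Theorem \ref{main}}

Let $n_0=m+1+k_0$ and $k=n-m-1$. The group $\Gamma$ embeds in $\Q^m$. By adjoining one element at a time, we can write $\Gamma=\bigcup_j\Gamma_j$, where $\Gamma_j\cong\Z^m$ is increasing and $\Gamma_{j+1}/\Gamma_j$ is cyclic of finite order $d_j$. In suitable bases of $\Gamma_j$ and $\Gamma_{j+1}$, the inclusion is the matrix $\operatorname{diag}(1,\dots,1,d_j)$.

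We construct standard metrics $\omega_j$ on $Y$, points $p_j\in Y$, and identifications $\pi_1(Y,p_j)=\Gamma_j$. Start with any standard metric. Suppose that $\omega_j$ has been chosen, with end $q(\rho)+c|w|^2$. The sets
$$\{e^{-T}|\zeta|^2+T^{-1-\eps}(q(\rho)+c|w|^2)<T^{1/2}\}$$
are relatively compact and exhaust $Y$ as $T\to\infty$. Each is the product of an $m$-torus and an open ellipsoid, and its inclusion in $Y$ is a homotopy equivalence. Since $\omega_j$ is complete, one of these sets contains the closed ball $\bar B_{\omega_j}(p_j,j)$ and the image of the previous set $U_{j-1}$. Call it $U_j$.

A monomial change of $z$ by an element of $GL_m(\Z)$ preserves the class of standard metrics. So we may assume that the coordinate circles form the chosen basis of $\Gamma_j$. Apply Theorem \ref{ext}(2), with $d=d_j$, to a neighborhood of $\bar U_j$. We obtain a standard metric $\omega_{j+1}$ and a holomorphic isometric embedding $\iota_j$. Put $p_{j+1}=\iota_j(p_j)$. Since $e^{w/R}$ has a logarithm on $U_j$, the map $\iota_j$ induces $\operatorname{diag}(1,\dots,1,d_j)$ on fundamental groups. We identify this map with the inclusion $\Gamma_j\subset\Gamma_{j+1}$.

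Let $M$ be the increasing union of the $U_j$ along the maps $\iota_j$. It is a K\"ahler manifold of dimension $n$ with positive Ricci curvature. The closed ball of radius $j$ about the base point is the compact set $\bar B_{\omega_j}(p_j,j)\subset U_j$, so $M$ is complete. Every compact subset of $M$ lies in some $U_j$. Hence
$$\pi_1(M)=\varinjlim\Gamma_j=\Gamma,\qquad \pi_i(M)=\varinjlim\pi_i(U_j)=0\quad(i\ge2).$$
In particular the universal cover of $M$ is contractible. \hfill$\blacksquare$

\medskip
\noindent{\bf Proof of Corollary \ref{cor}.}
Groups of finite positive rank occur by Theorem \ref{main}, and the trivial group occurs for $\mathbb{CP}^1$. Conversely, let $M$ be complete with $\Ric\ge0$. By Milnor \cite{Mi}, every finitely generated subgroup of $\pi_1(M)$ has polynomial growth of degree at most $\dim_\R M$. So an abelian $\pi_1(M)$ has finite rank. \hfill$\blacksquare$

\end{document}
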